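\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}

\begin{document}

\title[Onsager's conjecture for axisymmetric flows]{Onsager's conjecture for the $3D$ axisymmetric swirl-free Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
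We prove the flexible half of Onsager's conjecture for axisymmetric swirl-free flows in $\R^3$. For every $\alpha<\frac13$, this class contains $C^\alpha$ weak solutions of the Euler equations with any prescribed smooth positive kinetic energy. Moreover, a dense set of initial data in the class admits infinitely many such solutions with strictly decreasing energy. Following Brkic and Wiedemann, who constructed bounded solutions, we regard an axisymmetric flow as a planar flow of density $r$. The new ingredient is a Newton--Nash iteration which is local in space and time, and therefore never reaches the axis, where this density vanishes.
\end{abstract}

\maketitle

\section{Introduction}

How rough must an ideal flow be in order to lose kinetic energy? For the incompressible Euler equations
\begin{equation}\label{euler}
\begin{cases}
\partial_tu+\dv_\bx(u\otimes u)+\nabla_\bx p=0\\
\dv_\bx u=0,
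\end{cases}
\end{equation}
Onsager \cite{Ons} predicted that the dividing line is the H\"older exponent $\frac13$. Above this exponent the energy is conserved \cite{CET,DR}. Below it, the programme begun by De Lellis and Sz\'ekelyhidi \cite{DLS} led to the non-conservative solutions of Isett \cite{Isett}, to solutions with prescribed energy \cite{BDSV}, and to the density of data with infinitely many admissible solutions \cite{DS,DRS}. These results use the third dimension to keep waves of different directions apart. The planar case was settled later by Giri and Radu \cite{GR}; see \cite{DLY} for prescribed energy and \cite{GS} for another approach.

Besides planar flows, the classical family of flows with two-dimensional dynamics is that of axisymmetric flows without swirl. In cylindrical coordinates they have the form $u=v_r(r,z,t)e_r+v_z(r,z,t)e_z$, and \eqref{euler} becomes the system
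\begin{equation}\label{axi}
\begin{cases}
\partial_tv+(v_r\partial_r+v_z\partial_z)v+(\partial_rp,\partial_zp)=0\\
\partial_r(rv_r)+\partial_z(rv_z)=0
\end{cases}
\end{equation}
for $v=(v_r,v_z)$ on the half-plane $\Hp=(0,\infty)\times\R$. Unlike planar flows, they can have finite energy in $\R^3$, and they stretch vorticity. Smooth data give global smooth solutions \cite{UY,SY,Dan}, and energy conservation under assumptions on the vorticity was studied in \cite{NS}.

None of the H\"older constructions above respects rotational symmetry. Convex integration within this class was first carried out by Brkic and Wiedemann \cite{BW}. They observed that solutions of \eqref{axi} can be obtained from planar compressible flows with the stationary density $\rho=r$, and deduced that admissible solutions of \eqref{axi} are not unique. Their solutions are merely bounded. So are those obtained in \cite{BMT} for the lake equations, of which \eqref{axi} is an instance. The H\"older continuous compressible flows of \cite{MQ} are three-dimensional and have time-dependent density, so the link of \cite{BW} does not apply to them. To our knowledge, no continuous non-conservative solution of \eqref{axi} has appeared in the literature, at any H\"older exponent.

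This leaves two questions, which we answer in this paper:
\begin{itemize}
\item \emph{Onsager's threshold under symmetry}: Can an axisymmetric swirl-free flow of class $C^\alpha$ dissipate energy for every $\alpha<\frac13$?
\item \emph{Non-uniqueness up to the threshold}: Do such flows fail to be determined by their initial data, even if the energy is required to decrease?
\end{itemize}

\begin{thm}\label{thm1}
Let $0<\alpha<\frac13$ and $T>0$, and let $e\colon[0,T]\to(0,\infty)$ be smooth. Then \eqref{euler} has an axisymmetric swirl-free weak solution $u\in C^\alpha(\R^3\times[0,T])\cap C([0,T];L^2(\R^3))$ with
\[
\frac12\int_{\R^3}|u(\bx,t)|^2\,d\bx=e(t)\qquad\text{for all }t\in[0,T].
\]
\end{thm}

\begin{thm}\label{thm2}
Let $0<\alpha<\frac13$ and $T,\eps_0>0$. Let $U$ be the smooth solution of \eqref{euler} with an axisymmetric, swirl-free, solenoidal datum in $\bigcap_sH^s(\R^3)$, and let $\mathcal O\subset\R^3$ be a non-empty open set invariant under rotations about the axis. Then there are uncountably many axisymmetric swirl-free weak solutions $u$ of \eqref{euler}, all with the same initial datum, such that
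\begin{enumerate}[(i)]
\item $\|u-U\|_{C^\alpha(\R^3\times[0,T])}+\|u-U\|_{C([0,T];L^2)}<\eps_0$,
\item the kinetic energy of $u$ is strictly decreasing on $[0,T]$,
\item $u$ is smooth outside $K\times[0,T]$ for a compact set $K\subset\mathcal O$.
\end{enumerate}
\end{thm}

In view of \cite{CET,DR}, the range $\alpha<\frac13$ is optimal up to the endpoint. By Theorem~\ref{thm2}, the data with infinitely many dissipative $C^\alpha$ solutions of \eqref{axi} are dense among all axisymmetric swirl-free solenoidal fields in $L^2(\R^3)$. We make no claim about $\alpha=\frac13$, nor about the local energy inequality, which is satisfied by the bounded solutions constructed in \cite{BW}.

Let us describe the proof. We start from the link of \cite{BW}, except that we leave the pressure free. The momentum $rv$ is then a planar solenoidal field, and the Reynolds stress is a planar symmetric tensor with the Euclidean divergence. Two difficulties arise which have no counterpart on the two-dimensional torus.

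The first is the axis. Shear waves of different directions in the plane must intersect. Giri and Radu, building on Cheskidov and Luo \cite{CL}, therefore switch them on at different times, and they cancel the resulting oscillation of the stress by solving the linearized Euler equations. This Newton correction is non-local. In our setting it would carry errors to the axis, where the density vanishes. We separate the waves in thin \emph{travelling bands} instead. The stress to be cancelled then oscillates in space as well as in time, and the linearized equations can be solved to sufficient accuracy by an explicit expansion which does not enlarge supports.

The second difficulty is that an isotropic stress is no longer a pressure. In fact, no compactly supported subsolution has a stress which is non-negative and somewhere positive definite (Remark~\ref{obstruction}). We therefore put the positive stress needed for \emph{all} stages into the first subsolution, which solves a forced Euler system. In compensation, the gradient of the density provides an explicit inverse of the divergence and a stress that adjusts the energy at no cost (Lemma~\ref{solver}).

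The alternation of a linear correction with shear waves, and the time frequency of the switching, are taken from \cite{GR}. Travelling waves also appear in \cite{DLY}. Slowly growing supports go back to \cite{IO}. Our way of counting material derivatives, and the iterated local inversion of the divergence, follow \cite{BMNV}.

In Section 2 we deduce both theorems from a subsolution criterion. Section 3 reduces the criterion to one iteration step, which is carried out in Section 4. Two technical lemmas are proved in the appendix.

\section{Weak solutions of the axisymmetric Euler equations and planar subsolutions with density $r$}

Points of $\R^3$ are denoted by $\bx$ and points of $\Hp$ by $x=(r,z)$. The symbols $\nabla$, $\dv$ and $\nabla^\perp=(-\partial_z,\partial_r)$ denote the Euclidean operators in $(r,z)$, and $dx=dr\,dz$. For a vector field $v$ on $\Hp$ we write $v^\sharp=v_re_r+v_ze_z$. Fields of this form are called \emph{axisymmetric and swirl-free}.

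\begin{Defi}
A weakly solenoidal $u\in C([0,T];L^2(\R^3;\R^3))$ is a \emph{weak solution} of \eqref{euler} if
\[
\int_0^T\!\!\int_{\R^3}u\cdot\partial_t\varphi+u\otimes u:\nabla_\bx\varphi\,d\bx\,dt+\int_{\R^3}u(\cdot,0)\cdot\varphi(\cdot,0)\,d\bx=0
\]
for all solenoidal $\varphi\in C_c^\infty(\R^3\times[0,T);\R^3)$. No symmetry is required of $\varphi$.
\end{Defi}

\begin{Defi}
A \emph{subsolution} on a time interval $J$ is a smooth triple $(v,p,R)$ on $\Hp\times J$, with $R$ a symmetric $2\times2$ matrix field, such that
\begin{equation}\label{sub}
\begin{cases}
\mathcal N(v)+r\nabla p+\dv R=0\\
\dv(rv)=0,
\end{cases}
\qquad \mathcal N(v):=\partial_t(rv)+\dv(rv\otimes v).
\end{equation}
Its \emph{energy} is the function of time $\En(v,R)=\pi\int_\Hp\big(r|v|^2+\tr R\big)\,dx$.
\end{Defi}

Here $\mathcal N(v)$ is the inertial term of a planar fluid of density $r$. The next lemma is the link of \cite{BW}, with a stress and a free pressure.

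\begin{lem}\label{link}
Put $R^\sharp=r^{-1}\sum_{i,j\in\{r,z\}}R_{ij}\,e_i\otimes e_j$. Then \eqref{sub} holds if and only if $u=v^\sharp$ satisfies
\[
\partial_tu+\dv_\bx(u\otimes u+R^\sharp)+\nabla_\bx p=0,\qquad\dv_\bx u=0
\]
away from the axis. Moreover, $\En(v,0)=\frac12\int_{\R^3}|u|^2\,d\bx$.
\end{lem}

\begin{proof}
The formulas for the divergence in cylindrical coordinates give $\dv_\bx v^\sharp=r^{-1}\dv(rv)$ and $\dv_\bx R^\sharp=r^{-1}(\dv R)^\sharp$. Also $u\otimes u=(rv\otimes v)^\sharp$, and the volume element is $r\,dr\,d\theta\,dz$.
\end{proof}

\begin{rk}\label{obstruction}
Suppose that $v$ and $R\ge0$ in \eqref{sub} are supported in a fixed compact subset of $\Hp$. Test the equation with $r^{-1}\nabla^\perp h$, where $h\in C_c^\infty(\Hp)$ equals $z$ near that set. The pressure drops out. So does the time derivative, because $\int v_r\,dz=0$ for each $r$. What remains is
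\[
\int_\Hp r^{-2}\big(rv_r^2+R_{rr}\big)\,dx=0.
\]
Hence $R_{rr}=0$ and $v_r=0$, and then $v=0$. The usual starting point for a localized convex integration scheme is thus unavailable. Related identities for smooth flows appear in \cite{JX,CJ}.
\end{rk}

Fix a point $(r_0,z_0)\in\Hp$ and a number $0<d<r_0/4$, and define the squares
\[
Q^s=\{|r-r_0|<sd,\ |z-z_0|<sd\},\qquad Q_q=Q^{1-2^{-q-1}}\quad(q\ge0).
\]
Thus $Q_0\subset Q_1\subset\dots\subset Q^1$ and $Q^3\Subset\Hp$. ``Supported in $Q$'' will always mean supported in a compact subset of $Q$, uniformly in time. We write $\partial^\gamma$ for a derivative in space and time, and $C^k$ norms refer to space and time.

\begin{lem}\label{solver}
\leavevmode
\begin{enumerate}[(i)]
\item Let $F$ be a smooth vector field supported in $Q_q$ with $\int F_z\,dx=0$ at each time. Then there are a symmetric $Y$ and a scalar $P$, smooth and supported in $Q_q$, such that
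\[
\dv Y+r\nabla P=F,\qquad\|Y\|_{C^k}\le C_k\|F\|_{C^k}\quad(k\ge0).
\]
The constants do not depend on $q$, and $(Y,P)$ at time $t$ depends only on $F(\cdot,t)$.
\item There are a symmetric $R^\circ$ and a scalar $p^\circ$ in $C_c^\infty(Q_0)$ with $\dv R^\circ+r\nabla p^\circ=0$ and $\pi\int\tr R^\circ\,dx=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Choose smooth functions $h_1(r)$ and $h_2(z)$ of integral one such that $h_1h_2$ is supported in $Q_0$. Let $f(r)=\int F_z\,dz$ and define successively
\begin{gather*}
Y_{rz}=h_2(z)\int_0^rf\,dr',\qquad G=F_r-\partial_zY_{rz},\qquad P=-h_1(r)\int_0^\infty G\,dr',\\
Y_{rr}=\int_0^r(G-r'\partial_rP)\,dr',\qquad Y_{zz}=\int_{-\infty}^z(F_z-h_2f)\,dz'-rP.
\end{gather*}
The three indefinite integrals have compact support, because $\int f\,dr=0$, $\int r\partial_rP\,dr=-\int P\,dr=\int G\,dr$ and $\int h_2\,dz=1$. The equation follows by differentiation. No derivatives are lost, since $\partial_zY_{rz}$ and $\partial_rP$ only differentiate $h_2$ and $h_1$.

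(ii) Take $h\in C_c^\infty(Q_0)$ with $\int h\,dx=\frac1{3\pi}$, and set $p^\circ=\partial_rh$ and $R^\circ=\operatorname{diag}(h-r\partial_rh,\,-r\partial_rh)$. Then the equation holds and $\int\tr R^\circ\,dx=3\int h\,dx$.
\end{proof}

Consequently, for any smooth $g(t)$, adding $g\cdot(0,p^\circ,R^\circ)$ to a subsolution gives a subsolution whose energy is larger by $g$.

We now describe the subsolutions from which we start. Given $0<\alpha<\frac13$, fix $\beta$ and $b$ with
\begin{equation}\label{betab}
\alpha<\beta<\tfrac13,\qquad 0<\eta:=b-1\le\beta,\qquad 2\beta b<\tfrac13+\beta.
\end{equation}
For a large number $\lambda_0$ let
\[
\lambda_{q+1}=\lambda_q^b,\qquad\delta_q=\lambda_q^{-2\beta},\qquad J_q=[-2^{-q},T+2^{-q}].
\]
Choose $\chi_{q+1}\in C_c^\infty(Q_{q+1})$, equal to one on the $2^{-q-3}d$-neighbourhood of $Q_q$, with $\|\chi_{q+1}\|_{C^k}\le C_k2^{qk}$. For a smooth function $c\colon J_0\to(0,\infty)$ define the \emph{reserve}
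\[
\Sigma_q=c(t)\sum_{j>q}\delta_j\chi_j^2\,\Id .
\]
Since $\delta_j$ decays doubly exponentially, $\|\Sigma_0\|_{C^k}\le C_k\delta_1$ uniformly for $\lambda_0\geq2$.

\begin{thm}[Subsolution criterion]\label{criterion}
Let $c$ and constants $B_k$, $k\geq0$, be given, and let $\lambda_0$ be sufficiently large. Suppose that $(\bar v,\bar p,\Sigma_0+E_0)$ is a subsolution on $J_0$ with finite energy, that $E_0$ is supported in $Q_0$, and that
\[
\|\bar v\|_{C^k(Q^3\times J_0)}\le B_k,\qquad\|E_0\|_{C^k}\le B_k\delta_2\qquad\text{for all }k.
\]
Then there are subsolutions $(v_q,p_q,R_q)$ on $[0,T]$, equal to $(\bar v,\bar p,0)$ outside $Q^1$, such that $R_q\to0$ uniformly and $v_q-\bar v$ converges in $C^\alpha(\Hp\times[0,T])$. The limit $v_\infty$ of $v_q$ satisfies
\[
\|v_\infty-\bar v\|_{C^\alpha}\le C\lambda_0^{\alpha-\beta},\qquad\En(v_\infty,0)=\En(\bar v,\Sigma_0+E_0)\quad\text{on }[0,T],
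\]
with $C$ independent of $\lambda_0$. If two such starting subsolutions have the same $\bar v$, and the same $E_0$ for $t\le T/2$, then the two limits agree for $t\le T/4$.
\end{thm}

This is proved in Sections 3 and 4. We first provide starting subsolutions and deduce the main results. Recall that an axisymmetric, swirl-free, solenoidal datum in $\bigcap_sH^s$ generates a solution $U$ of \eqref{euler} of the same symmetry which belongs to $C^\infty(\R;H^s)$ for all $s$ \cite{UY,SY,Dan}.

\begin{lem}\label{start}
Let $U$ be such a solution and let $c$ be given. For large $\lambda_0$ there is a subsolution $(\bar v,\bar p,\Sigma_0)$ on $J_0$ such that $\bar u=\bar v^\sharp$ and $\bar p$ are smooth on $\R^3\times J_0$ and
\[
\|\partial_t^k(\bar u-U)\|_{C(J_0;H^s)}\le C_{k,s}\delta_1\qquad\text{for all }k,s,
\]
with constants independent of $\lambda_0$.
\end{lem}

\begin{proof}
The force $f=-r^{-1}(\dv\Sigma_0)^\sharp$ is smooth, compactly supported away from the axis, and of size $O(\delta_1)$ in every $C^k$. Solve the Euler equations with this force and with $\bar u(-1)=U(-1)$. A unique smooth solution exists as long as its $H^3$ norm stays bounded \cite{Kato}. For integers $s\ge3$ the usual energy estimate gives
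\[
\tfrac d{dt}\|\bar u-U\|_{H^s}\le C_s\big(\|U\|_{H^{s+1}}+\|\bar u-U\|_{H^3}\big)\|\bar u-U\|_{H^s}+\|f\|_{H^s}.
\]
For small $\delta_1$, the case $s=3$ yields existence on $J_0$ and the bound in $H^3$. The bounds for larger $s$ follow from Gronwall's inequality, and those for time derivatives from the equation. By uniqueness, $\bar u$ is invariant under rotations about the axis and under reflections in planes containing it, so it is axisymmetric and swirl-free. Now apply Lemma~\ref{link}.
\end{proof}

Suppose we apply Theorem~\ref{criterion} to this $\bar v$, with $E_0$ a time-dependent multiple of $R^\circ$ and the corresponding pressure. Then the system of Lemma~\ref{link} holds for $(v_q,p_q,R_q)$ classically on all of $\R^3$, because nothing is changed near the axis. Testing with a solenoidal field and letting $q\to\infty$, we see that $u=v_\infty^\sharp$ is a weak solution of \eqref{euler}. The difference $u-\bar u$ is supported in the solid torus generated by $\overline{Q^1}$, and it tends to zero in $C^\alpha$ as $\lambda_0\to\infty$.

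\begin{proof}[Proof of Theorem~\ref{thm1}]
Extend $e$ to a smooth positive function on $J_0$. Take $U=0$ and $c=e/(2\pi\int\chi_1^2\,dx)$. The function
\[
g=\En(\bar v,\Sigma_0)-\delta_1e=\tfrac12\|\bar u\|_{L^2}^2+2\pi c\sum_{j\ge2}\delta_j\int\chi_j^2\,dx
\]
is $O(\delta_1^2+\delta_2)=O(\delta_2)$ in every $C^k$. Theorem~\ref{criterion} with $E_0=-gR^\circ$ therefore gives a solution $u$ with kinetic energy $\delta_1e(t)$. For $A>0$, the field $Au(\bx/A,t)$ is again a solution, and its energy is $A^5\delta_1e(t)$. Choose $A=\delta_1^{-1/5}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Place $Q^3$ so that the solid torus it generates lies in $\mathcal O$. Write $U=V^\sharp$, and set $B_*=1+\sup_{Q^1\times J_0}|\dv V|$ and $c(t)=\exp(-(B_*+1)t)$. For large $\lambda_0$ we have $|\dv\bar v|\le B_*$ on $Q^1\times J_0$. With $\varsigma=\sum_{j\ge1}\delta_j\chi_j^2$, the energy identity for the forced equations gives
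\[
\frac d{dt}\En(\bar v,\Sigma_0)=2\pi\int(c\dv\bar v+c')\,\varsigma\,dx\le-2\pi c\,\delta_1\int\chi_1^2\,dx.
\]
Fix a smooth $g(t)$ which vanishes for $t\le T/2$ and has $g(T)=1$. For $s\in[0,1]$ apply Theorem~\ref{criterion} with $E_0=s\delta_2gR^\circ$; one $\lambda_0$ works for all $s$. The resulting solution has kinetic energy $\En(\bar v,\Sigma_0)+s\delta_2g$. This is strictly decreasing if $\lambda_0$ is large, since $\delta_2/\delta_1\to0$. All these solutions agree on $[0,T/4]$, and their energies at time $T$ are pairwise different. Properties (i) and (iii) follow from Lemma~\ref{start} and the discussion after it.
\end{proof}

\section{The convex integration scheme}

We fix the remaining parameters in the following order:
\begin{equation}\label{fixed}
\begin{gathered}
\eps=\tfrac1{12}\,\eta\,\min\{\beta,\ \tfrac13+\beta-2\beta b\},\qquad N=\lceil2/\eps\rceil,\\
M=\lceil(N+1)(1+2/\eta)\rceil,\qquad L=\lceil(M+5)/\eps\rceil.
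\end{gathered}
\end{equation}
Constants, including those implicit in $\lesssim$, may depend on the fixed data and on the number of derivatives taken. They never depend on $\lambda_0$, on $q$, or on the time index $n$ used below. Estimates are understood on $Q^3$, except that those involving flow maps are needed, and claimed, only on $Q^1$.

Material derivatives $D_v=\partial_t+v\cdot\nabla$ will be cheaper than spatial ones, but only up to a fixed order. The following notation records this.

\begin{Defi}
A \emph{frame} is a tuple $\fF=(v;\Lambda,\mu,m_0)$, where $v$ is a smooth vector field, $1\le\mu\le\Lambda$, and $m_0\geq0$ is an integer. A \emph{word} $W$ is a composition of $|W|\ge0$ operators from $\{\partial_r,\partial_z,D_v\}$. If $m$ of them equal $D_v$, its \emph{weight} is
\[
\fF(W)=\Lambda^{|W|}(\mu/\Lambda)^{\min\{m,m_0\}}.
\]
We say that $f=O(A)$ \emph{in} $\fF$ if $|Wf|\le C_WA\,\fF(W)$ for every word $W$.
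\end{Defi}

\begin{lem}\label{calc}
In a frame $\fF=(v;\Lambda,\mu,m_0)$ the following rules hold.
\begin{enumerate}[(i)]
\item If $f=O(A)$ and $g=O(A')$, then $fg=O(AA')$. If $f=O(1)$ takes values in a fixed compact set near which $H$ is smooth, then $H(f)=O(1)$.
\item If $f=O(A)$, then $\nabla f=O(A\Lambda)$. If $m_0\ge1$, then also $D_vf=O(A\mu)$ in $(v;\Lambda,\mu,m_0-1)$.
\item If $f=O(A)$, then the same holds in each of the frames
\begin{enumerate}[(a)]
\item $(v;\Lambda',\mu',m_0')$, where $\Lambda'\ge\Lambda$, $\mu'\ge\mu$ and $m_0'\le m_0$;
\item $(v;\Lambda,\mu',m_0')$, where $\mu'\ge\mu$ and $(\mu/\Lambda)^{m_0}\le(\mu'/\Lambda)^{m_0'}$;
\item $(v';\Lambda,\mu,m_0)$, where $v'-v=O(\mu/\Lambda)$ in $\fF$.
\end{enumerate}
\item Let $v=O(1)$. Then $f=O(A)$ implies $|\partial^\gamma f|\lesssim A\Lambda^{|\gamma|}$. Conversely, this bound for $|\gamma|\le L$ implies $|Wf|\lesssim A\Lambda^{|W|}$ for $|W|\le L$. If $|\partial^\gamma h|\lesssim\mu^{|\gamma|}$ for all $\gamma$, then $h=O(1)$.
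\item If $\Theta$ is real, $\nabla\Theta=O(\Lambda)$, and $D_v\Theta$ is a constant of size $\lesssim\mu$, then $g(\Theta)=O(1)$ for every fixed smooth periodic $g$.
\item Let $\tau\ge1/\mu$. Suppose that $D_vf=Bf+g$ for $|t-t_0|\le2\tau$ and $f(\cdot,t_0)=0$, where $\nabla v$ and the matrix $B$ are $O(1/\tau)$ and $g=O(A/\tau)$. Then $f=O(A)$ at all points whose trajectories stay in $Q^3$ between the times $t$ and $t_0$.
\end{enumerate}
\end{lem}

The proof is in the appendix. Set
\[
\nu_q=\delta_q^{1/2}\lambda_q,\qquad\tau_q=\lambda_q^{-2\eps}\nu_q^{-1},\qquad\fF_q=(v_q;\lambda_q,\nu_q,M).
\]
We say that a subsolution $(v_q,p_q,\Sigma_q+E_q)$ on $J_q$ is \emph{of level $q$} if $v_q-\bar v$, $p_q-\bar p$ and $E_q$ are supported in $Q_q$, and
\begin{align}
\En(v_q,\Sigma_q+E_q)&=\En(\bar v,\Sigma_0+E_0),\qquad|v_q-\bar v|\le1-2^{-q},\label{ind0}\\
|Wv_q|&\le\lambda_q^\eps\,\fF_q(W)&&\text{for }|W|\le L+1,\label{ind1}\\
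|W\nabla v_q|&\le\lambda_q^\eps\nu_q\,\fF_q(W)&&\text{for }|W|\le L,\label{ind2}\\
|WE_q|&\le\lambda_q^{-\eps}\delta_{q+1}\,\fF_q(W)&&\text{for }|W|\le L.\label{ind3}
\end{align}

\begin{prop}[Perturbation property]\label{step}
Let $\lambda_0$ be sufficiently large. For every subsolution of level $q$ there is one of level $q+1$ with
\begin{equation}\label{increment}
|v_{q+1}-v_q|+\lambda_{q+1}^{-1}|\nabla_{x,t}(v_{q+1}-v_q)|\lesssim\delta_{q+1}^{1/2}.
\end{equation}
For fixed $\bar v$, the pair $(v_{q+1},E_{q+1})$ at time $t$ is determined by $(v_q,E_q)$ on $[t-4\tau_q,t+4\tau_q]$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{criterion}]
The starting subsolution is of level $0$ if $\lambda_0$ is large. Indeed, all weights are at least one, the derivatives of $\bar v$ are bounded independently of $\lambda_0$, and $\delta_2/\delta_1=\lambda_0^{-2\beta b\eta}\le\lambda_0^{-2\eps}$.

Iterate Proposition~\ref{step} and put $R_q=\Sigma_q+E_q$. Then $|R_q|\lesssim\delta_{q+1}\to0$. By \eqref{increment} and interpolation, $\|v_{q+1}-v_q\|_{C^\alpha}\lesssim\lambda_{q+1}^{\alpha-\beta}$, which gives the convergence and the asserted bound. The energy identity passes to the limit because all changes take place in $Q^1$. The last assertion follows from $4\sum_q\tau_q\le T/4$, which holds for large $\lambda_0$.
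\end{proof}

We now prepare the proof of Proposition~\ref{step}. Fix $q$ and abbreviate $\lambda=\lambda_q$, $\lambda_+=\lambda_{q+1}$, $\nu_+=\nu_{q+1}$, $\delta=\delta_{q+1}$, $\tau=\tau_q$ and $\chi=\chi_{q+1}$. Define
\begin{gather*}
\ell=\lambda^{-1-2\eps},\qquad\Lambda=\lambda^{1+3\eps},\qquad\kappa=\lambda^{1+4\eps},\\
\mu=\delta^{1/2}\lambda^{1+\eta/3},\qquad\delta_*=\delta_{q+2}\lambda_+^{-2\eps}.
\end{gather*}
The bands will have spatial frequency $\kappa$ and time frequency $\mu$, and $\delta_*$ is the size we must achieve for the new error. From \eqref{betab} and \eqref{fixed} we obtain
\begin{equation}\label{par1}
\mu\tau=\lambda^{(\frac13-\beta)\eta-2\eps}\ge\lambda^\eps,\qquad\mu\le\lambda,\qquad\mu/\nu_+=\lambda^{-2\eta/3},\qquad\delta_*\ge\lambda^{-2}.
\end{equation}
The relative sizes of the four errors to come are
\begin{gather*}
\frac{\delta\kappa^2}{\mu^2}=\lambda^{8\eps-2\eta/3},\qquad
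\sigma:=\frac{\tau\delta\kappa^2}{\mu}=\lambda^{6\eps-(\frac13+\beta)\eta},\\
\frac{\mu}{\delta^{1/2}\lambda_+}=\lambda^{-2\eta/3},\qquad
\frac\kappa{\lambda_+}=\lambda^{4\eps-\eta}.
\end{gather*}
Each is at most $\lambda^{8\eps-(\frac13+\beta)\eta}$, whereas $\delta_*/\delta=\lambda^{-2\beta b\eta-2b\eps}$. Since $b\le2$, the choice of $\eps$ gives
\begin{equation}\label{par2}
\max\Big\{\frac{\delta\kappa^2}{\mu^2},\ \sigma,\ \frac\mu{\delta^{1/2}\lambda_+},\ \frac\kappa{\lambda_+}\Big\}\le\frac{\delta_*}\delta\le\lambda^{-\eps}.
\end{equation}
This is where $\beta<\frac13$ is needed. We call a function $f$ \emph{negligible} if
\[
|\partial^\gamma f|\lesssim\lambda^{-M-2}\lambda_+^{|\gamma|}\qquad\text{for }|\gamma|\le L.
\]

Let $\varrho$ be a smooth kernel supported in the unit ball of space-time, with integral one and vanishing moments of orders $1,\dots,L$. With $\varrho_\ell=\ell^{-3}\varrho(\cdot/\ell)$, set
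\[
v=\bar v+r^{-1}\big(r(v_q-\bar v)\big)*\varrho_\ell,\qquad E=E_q*\varrho_\ell,\qquad\fA=(v;\Lambda,\tau^{-1},M).
\]
Then $\dv(rv)=0$. For large $\lambda_0$, both $v-\bar v$ and $E$ are supported in $\{\chi=1\}$.

\begin{lem}\label{moll}
In $\fA$ we have $v=O(1)$, $\nabla v=O(\lambda^{-\eps}/\tau)$ and $E=O(\lambda^{-\eps}\delta)$. The fields $v-v_q$, $\partial_t(v-v_q)$, $v\otimes v-v_q\otimes v_q$ and $E-E_q$ are negligible.
\end{lem}

This is also proved in the appendix. The last tool inverts the divergence on oscillatory fields without using material derivatives.

\begin{lem}\label{phase}
Consider a frame $(v';\Lambda',\mu',m_0)$ in which $v'=O(1)$, and let $\lambda^\eps\Lambda'\le\Xi\le\lambda_+$. Let $\Theta$ be real with $\nabla\Theta=\Xi\zeta$, where $\zeta=O(1)$ and $|\zeta|\ge\frac12$, and let $D_{v'}\Theta$ be a constant of size $\lesssim\Xi$. Let $f=O(A)$ be a complex vector field supported in $Q_{q+1}$, with $A\lesssim\lambda^2$.

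Then there is a symmetric $Y=O(A/\Xi)$, supported in the support of $f$, such that $fe^{i\Theta}-\dv(Ye^{i\Theta})$ is negligible. In particular, $t\mapsto\int fe^{i\Theta}\,dx$ is negligible.
\end{lem}

\begin{proof}
The symmetric matrix
\[
Y_0=\frac1{i\Xi}\Big(\frac{f\otimes\zeta+\zeta\otimes f}{|\zeta|^2}-\frac{(f\cdot\zeta)\,\zeta\otimes\zeta}{|\zeta|^4}\Big)=O(A/\Xi)
\]
satisfies $fe^{i\Theta}-\dv(Y_0e^{i\Theta})=-(\dv Y_0)e^{i\Theta}$, and $\dv Y_0=O(\lambda^{-\eps}A)$ in the same frame. After $\lceil(M+4)/\eps\rceil$ repetitions the remaining amplitude is $O(\lambda^{-M-2})$. The remainder is negligible by Lemma~\ref{calc}(iv) and (v), applied in the frame $(v';\Xi,\Xi,0)$.
\end{proof}

\section{Travelling bands and the perturbation}

This section proves Proposition~\ref{step}. We take $\lambda_0$ so large that $\ell\le\tau$, that $4\tau\le2^{-q-1}$, and that trajectories of the velocity fields below which meet $Q^1$ stay in $Q^3$ for times up to $2\tau$. The rules (i), (ii) and (iii)(a) of Lemma~\ref{calc} are used without comment.

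We need the linearization of $\mathcal N$ in terms of a stream function. If $\dv(rv')=0$ and $y=r^{-1}\nabla^\perp\Psi$, then
\begin{equation}\label{lin}
\begin{gathered}
\mathcal N(v'+y)=\mathcal N(v')+\mathcal L_{v'}\Psi+\dv(ry\otimes y),\\
\mathcal L_{v'}\Psi:=\nabla^\perp D_{v'}\Psi+2(\nabla^\perp\Psi\cdot\nabla)v'.
\end{gathered}
\end{equation}
Indeed, the terms linear in $y$ are $r(D_{v'}y+y\cdot\nabla v')$. For $m=\nabla^\perp\Psi$ one has the planar identity $\nabla^\perp D_{v'}\Psi=D_{v'}m+(\dv v')m-m\cdot\nabla v'$. Since $\dv v'=-v_r'/r$, its right-hand side equals $r(D_{v'}y-y\cdot\nabla v')$.

\subsection*{Decomposition of the stress}
Let $t_n=n\tau$ and $\vartheta_n(t)=\vartheta(t/\tau-n)$, where $\vartheta\in C_c^\infty(-1,1)$ is such that $\sum_n\vartheta_n^2=1$. For $|t-t_n|\le2\tau$ let $\Phi_n=(\Phi_n^r,\Phi_n^z)$ solve
\[
D_v\Phi_n=0,\qquad\Phi_n(x,t_n)=x.
\]
Since $D_v\nabla\Phi_n=-\nabla\Phi_n\nabla v$, Lemmas~\ref{calc}(vi) and~\ref{moll} give $\nabla\Phi_n-\Id=O(\lambda^{-\eps})$ in $\fA$. By Lemma~\ref{calc}(iv), the functions $\vartheta_n$, $\chi$ and fixed powers of $r$ and $c$ are $O(1)$ in $\fA$.

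Let $\xi_j=(\cos\frac{j\pi}3,\sin\frac{j\pi}3)$ for $j=1,2,3$. The matrices $\xi_j^\perp\otimes\xi_j^\perp$ form a basis of the symmetric matrices, and their sum is $\frac32\Id$. For $I=(n,j)$ put $d_I=\nabla^\perp(\xi_j\cdot\Phi_n)=\xi_j^\perp+O(\lambda^{-\eps})$. For each $n$ we can then write
\[
\Id+\frac E{c\delta}=\sum_{j=1}^3\Gamma_I\,d_I\otimes d_I,
\]
where $\Gamma_I=\frac23+O(\lambda^{-\eps})$ is a smooth function of $\nabla\Phi_n$ and $E/(c\delta)$. Define
\[
a_I=(rc\delta\,\Gamma_I)^{1/2}\chi\vartheta_n,\qquad S_I=r^{-1}a_I^2\,d_I\otimes d_I.
\]
Then $a_I=O(\delta^{1/2})$ and $S_I=O(\delta)$ in $\fA$. At any time at most six indices $I$ contribute. As $\chi=1$ on the support of $E$,
\begin{equation}\label{decomp}
S:=\sum_IS_I=c\delta\chi^2\Id+E,\qquad\Sigma_q+E_q=\Sigma_{q+1}+S+(E_q-E).
\end{equation}

\subsection*{The bands}
Choose smooth $2\pi$-periodic functions $g_1,\dots,g_4$ with pairwise disjoint supports, such that each $g_j^2$ has mean one. Set
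\[
s_n=\begin{cases}\kappa\Phi_n^r+\mu t&n\text{ even},\\ \kappa\Phi_n^z+\sqrt2\,\mu t&n\text{ odd},\end{cases}
\qquad G_I=g_j(s_n)\,g_4(s_{n+1}),\qquad\tilde a_I=a_IG_I.
\]
Both phases in $G_I$ are defined on the support of $\vartheta_n$. The point of this definition is that
\begin{equation}\label{disjoint}
\tilde a_I\,\tilde a_{I'}=0\qquad\text{for }I\ne I'.
\end{equation}
To see this, let $I'=(n',j')$ with $n'\ge n$. If $n'=n$, the product contains $g_j(s_n)g_{j'}(s_n)=0$. If $n'=n+1$, it contains $g_4(s_{n+1})g_{j'}(s_{n+1})=0$. Otherwise $\vartheta_n\vartheta_{n'}=0$.

Expanding in a Fourier series, we have
\[
G_I^2-1=\sum_{k\in\mathbb Z^2\setminus\{0\}}\hat g_{j,k}\,e^{i\Theta_{n,k}},\qquad\Theta_{n,k}=k_1s_n+k_2s_{n+1},
\]
with rapidly decaying coefficients. Every mode oscillates in space and in time. First, $\nabla\Theta_{n,k}=\kappa\zeta$, where $\zeta$ equals $(k_1,k_2)$ or $(k_2,k_1)$ up to $O(\lambda^{-\eps}|k|)$ in $\fA$. Thus $|\zeta|\ge|k|/2$. Second, $\omega=D_v\Theta_{n,k}$ is the constant $\mu(k_1+\sqrt2k_2)$ or $\mu(\sqrt2k_1+k_2)$. Since $m^2-2l^2$ is a non-zero integer for integers $(m,l)\ne0$, we get
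\[
\frac\mu{2|k|}\le|\omega|\le2|k|\mu.
\]

In all estimates for a single mode, including those from Lemmas~\ref{calc}(v) and~\ref{phase}, the constant for a given word grows at most polynomially in $|k|$. Such estimates can be summed against $\hat g_{j,k}$, and we suppress the dependence on $k$. A \emph{band sum of size $A$} is a field
\[
\operatorname{Re}\sum_{I,k}\hat g_{j,k}\,f_{I,k}\,e^{i\Theta_{n,k}},\qquad f_{I,k}=O(A)\text{ in }(v;\Lambda,\tau^{-1},M-N),
\]
with $f_{I,k}$ supported in the support of $a_I$. By Lemma~\ref{calc}(v), such a sum is $O(A)$, and $G_I$ is $O(1)$, in the frame
\[
\fB=(v;\kappa,\mu,M-N).
\]

\subsection*{The local Newton correction}
The waves will produce the stress $\sum G_I^2S_I$ rather than $S$. The next lemma compensates for the difference.

\begin{lem}\label{newton}
There are band sums $\Psi_1$, $P$ and $F_1$ of sizes $\delta/\mu$, $\delta$ and $\kappa\delta_*$, respectively, such that
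\[
\mathcal L_v\Psi_1+r\nabla P+\dv\sum_I(G_I^2-1)S_I=F_1.
\]
\end{lem}

\begin{proof}
By linearity it suffices to treat one mode $\Theta=\Theta_{n,k}$. Suppose that $f=O(A)$ in $(v;\Lambda,\tau^{-1},m_0)$ with $1\le m_0\le M$. Define
\[
\psi=\frac{f\cdot\zeta^\perp}{\kappa\omega|\zeta|^2}=O\Big(\frac A{\kappa\mu}\Big),\qquad
\varpi=\frac{i\,f\cdot\zeta}{\kappa r|\zeta|^2}=O\Big(\frac A\kappa\Big).
\]
These are chosen so that $-\kappa\omega\psi\zeta^\perp+i\kappa r\varpi\zeta=-f$. Therefore
\[
\mathcal L_v(\psi e^{i\Theta})+r\nabla(\varpi e^{i\Theta})+fe^{i\Theta}=f'e^{i\Theta},
\]
where
\[
f'=i\kappa\zeta^\perp D_v\psi+i\omega\nabla^\perp\psi+\nabla^\perp D_v\psi+2\big((i\kappa\psi\zeta^\perp+\nabla^\perp\psi)\cdot\nabla\big)v+r\nabla\varpi.
\]
In the frame $(v;\Lambda,\tau^{-1},m_0-1)$, each of these terms is $O(A/(\mu\tau))$ or $O(A\Lambda/\kappa)$. Hence $f'=O(\lambda^{-\eps}A)$ by \eqref{par1}. The support has not grown.

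Start from $f=e^{-i\Theta}\dv(S_Ie^{i\Theta})=O(\delta\kappa)$ with $m_0=M$. Perform this step $N$ times and add up the functions $\psi$ and $\varpi$. The final remainder has amplitude $\delta\kappa\lambda^{-N\eps}\le\kappa\lambda^{-2}\le\kappa\delta_*$.
\end{proof}

Put $y=r^{-1}\nabla^\perp\Psi_1$ and $\tilde v=v+y$. In $\fB$ we have
\[
y=O(\delta\kappa/\mu),\qquad\nabla y=O(\sigma/\tau).
\]
By \eqref{par2}, $\delta\kappa/\mu\le\min\{\mu/\kappa,\delta^{1/2}\}$. Lemma~\ref{calc}(iii)(c) thus transfers all estimates from $\fB$ to
\[
\tilde\fB=(\tilde v;\kappa,\mu,M-N).
\]
In this frame $\tilde v=O(1)$, $\nabla\tilde v=O(1/\tau)$ and $\tilde a_I=O(\delta^{1/2})$.

\subsection*{The shear waves}
For $|t-t_n|\le\tau$ let $D_{\tilde v}\tilde\Phi_n=0$ with $\tilde\Phi_n(x,t_n)=x$. The matrix $H=\nabla(\tilde\Phi_n-\Phi_n)$ vanishes at time $t_n$ and solves
\[
D_{\tilde v}H=-H\nabla\tilde v-\nabla(y\cdot\nabla\Phi_n).
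\]
The last term is $O(\sigma/\tau)$, so Lemma~\ref{calc}(vi) gives $H=O(\sigma)$ in $\tilde\fB$. Set
\[
\phi_I=\xi_j\cdot\tilde\Phi_n,\qquad\tilde d_I=\nabla^\perp\phi_I,\qquad\tilde S_I=r^{-1}\tilde a_I^2\,\tilde d_I\otimes\tilde d_I.
\]
Then $|\nabla\phi_I|\ge\frac12$, and $\tilde S_I-G_I^2S_I=O(\delta\sigma)$ in $\tilde\fB$. We define
\[
\Psi_2=\frac{\sqrt2}{\lambda_+}\sum_I\tilde a_I\sin(\lambda_+\phi_I),\qquad w=r^{-1}\nabla^\perp\Psi_2,\qquad v_{q+1}=v+y+w.
\]
A \emph{wave sum of size $A$} is a field
\[
\operatorname{Re}\sum_I\sum_{l=1,2}f_{I,l}\,e^{il\lambda_+\phi_I},\qquad f_{I,l}=O(A)\text{ in }(\tilde v;\kappa,\mu,M-N-1),
\]
with $f_{I,l}$ supported in the support of $a_I$. Band sums and wave sums of size $A$ are both $O(A)$ in
\[
\fC=(\tilde v;\lambda_+,\mu,M-N-1).
\]
Lemma~\ref{phase} applies term by term, with $\Xi=\kappa$ for band sums and with $\Xi=\lambda_+$ for wave sums.

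The principal part of $w$ is $w_0=\sqrt2\,r^{-1}\sum_I\tilde a_I\tilde d_I\cos(\lambda_+\phi_I)$. In $\fC$ we have $w_0=O(\delta^{1/2})$ and $w-w_0=O(\delta^{1/2}\kappa/\lambda_+)$. By \eqref{disjoint}, $rw_0\otimes w_0=\sum_I\tilde S_I(1+\cos(2\lambda_+\phi_I))$. Consequently
\begin{equation}\label{quadratic}
ry\otimes y+rw\otimes w=S+\sum_I(G_I^2-1)S_I+\sum_I\tilde S_I\cos(2\lambda_+\phi_I)+Z_1,
\end{equation}
where
\[
Z_1=ry\otimes y+\sum_I(\tilde S_I-G_I^2S_I)+r(w\otimes w-w_0\otimes w_0).
\]
The three parts of $Z_1$ have sizes $\delta^2\kappa^2/\mu^2$, $\delta\sigma$ and $\delta\kappa/\lambda_+$. So $Z_1=O(\delta_*)$ in $\fC$ by \eqref{par2}.

\subsection*{The new stress}
Apply \eqref{lin} twice, and use the equation for $v_q$ together with \eqref{decomp}, \eqref{quadratic} and Lemma~\ref{newton}. This gives
\begin{equation}\label{neweq}
\begin{split}
&\mathcal N(v_{q+1})+r\nabla(p_q+P)+\dv\Sigma_{q+1}\\
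&\qquad=\dv(Z_0+Z_1)+F_1+F_2+\partial_t\big(r(v-v_q)\big).
\end{split}
\end{equation}
Here $Z_0=r(v\otimes v-v_q\otimes v_q)+E-E_q$ is negligible, and
\[
F_2=\mathcal L_{\tilde v}\Psi_2+\sum_I(\dv\tilde S_I)\cos(2\lambda_+\phi_I).
\]
No derivative falls on the cosine, because $\tilde S_I\nabla\phi_I=0$.

Since $D_{\tilde v}\phi_I=0$, the material derivative in $\mathcal L_{\tilde v}\Psi_2$ acts only on $\tilde a_I$. Hence $F_2$ is a wave sum of size $\delta^{1/2}(\mu+\tau^{-1})+\delta\kappa$, which is $\lesssim\lambda_+\delta_*$ by \eqref{par1} and \eqref{par2}. Lemma~\ref{phase}, applied to $F_1$ and $F_2$, now yields
\[
F_1+F_2+\partial_t\big(r(v-v_q)\big)=\dv Y+F.
\]
The symmetric tensor $Y$ is a band sum plus a wave sum, both of size $\delta_*$, and $F$ is negligible and supported in $Q_{q+1}$.

We claim that $\int F_z\,dx=0$. By the equation for $v_q$, the left-hand side of \eqref{neweq} is the sum of $\partial_t(r(v_{q+1}-v_q))$, of $r\nabla P$, and of the divergence of a compactly supported tensor. The field $r(v_{q+1}-v_q)$ is solenoidal with compact support, so its integral vanishes. Also $\int r\partial_zP\,dx=0$. This proves the claim.

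Lemma~\ref{solver}(i) therefore gives $F=\dv Y'+r\nabla P'$, with $Y'$ negligible and with $Y',P'$ supported in $Q_{q+1}$. Setting
\[
E'=-(Z_0+Z_1+Y+Y'),
\]
we conclude that $(v_{q+1},\,p_q+P-P',\,\Sigma_{q+1}+E')$ is a subsolution.

\subsection*{The energy}
Let $\Delta(t)=\En(v_{q+1},\Sigma_{q+1}+E')-\En(v_q,\Sigma_q+E_q)$. Expand $|v_{q+1}|^2$, and use \eqref{decomp} and the trace of \eqref{quadratic}. The contributions of $S$, $Z_0$ and $Z_1$ cancel, and we find
\begin{align*}
\frac\Delta\pi=\int\Big[\,&2v\cdot\nabla^\perp\Psi_1+2\tilde v\cdot\nabla^\perp\Psi_2+\sum_I(G_I^2-1)\tr S_I\\
&+\sum_I\tr\tilde S_I\cos(2\lambda_+\phi_I)-\tr Y-\tr Y'\Big]\,dx.
\end{align*}
The last term is negligible. All the others are band sums or wave sums of size at most one, so their integrals are negligible by Lemma~\ref{phase}. Thus $\Delta$ is negligible. We finally define
\[
E_{q+1}=E'-\Delta R^\circ,\qquad p_{q+1}=p_q+P-P'-\Delta p^\circ.
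\]
By Lemma~\ref{solver}(ii), this is a subsolution with the same energy as the one at level $q$. The support conditions hold by construction.

\begin{proof}[End of the proof of Proposition~\ref{step}]
In $\fC$ we have shown that
\[
v_{q+1}=O(1),\quad\nabla v_{q+1}=O(\nu_+),\quad y=O(\delta^{1/2}),\quad w=O(\delta^{1/2}),\quad Z_1+Y=O(\delta_*).
\]
This frame allows only $M-N-1$ cheap material derivatives, but their cost $\mu$ is less than the required $\nu_+$. The surplus pays for the missing ones. Indeed, by \eqref{fixed} and \eqref{par1},
\[
(\mu/\nu_+)^{M-N-1}\le\lambda^{-(N+1)}\le(\nu_+/\lambda_+)^{N+1},
\]
and hence $(\mu/\lambda_+)^{M-N-1}\le(\nu_+/\lambda_+)^M$. By Lemma~\ref{calc}(iii)(b), the five estimates hold in $(\tilde v;\lambda_+,\nu_+,M)$. Since $w=O(\nu_+/\lambda_+)$ there, Lemma~\ref{calc}(iii)(c) shows that they hold in $\fF_{q+1}$.

If $f$ is negligible and $|W|\le L$, then Lemma~\ref{calc}(iv) gives
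\[
|Wf|\lesssim\lambda^{-M-2}\lambda_+^{|W|}\le\delta_*\,\fF_{q+1}(W).
\]
Thus $|WE_{q+1}|\lesssim\lambda_+^{-2\eps}\delta_{q+2}\,\fF_{q+1}(W)$ for $|W|\le L$. Only finitely many words occur in \eqref{ind1}--\eqref{ind3}, so for large $\lambda_0$ their constants are absorbed by the spare factor $\lambda_+^\eps$. This proves these three estimates at level $q+1$.

The bound \eqref{increment} follows from $v_{q+1}-v_q=(v-v_q)+y+w$ and Lemma~\ref{calc}(iv). For large $\lambda_0$ it implies $|v_{q+1}-v_q|\le2^{-q-1}$, which completes \eqref{ind0}.

Finally, the only operations that are not local in time are the mollification and the two transport problems. They reach over times $\ell$, $2\tau$ and $\tau$, respectively. This proves the statement on dependence, and shows that the new subsolution is defined on $J_{q+1}$.
\end{proof}

\section*{Appendix}

\subsection*{Calculus of frames}

\begin{proof}[Proof of Lemma~\ref{calc}]
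If the letters of $W$ are distributed among subwords $W_0,\dots,W_l$, then $\prod_j\fF(W_j)\le\fF(W)$. This holds because $m\mapsto\min\{m,m_0\}$ is subadditive and $\mu\le\Lambda$. Part (i) now follows from the product and chain rules. Parts (ii), (iii)(a) and (iii)(b) are direct comparisons of weights. For (iii)(b), distinguish the cases $m\le m_0$ and $m>m_0$.

For (iii)(c), let $W$ contain $m$ copies of $D_{v'}$, and substitute $D_{v'}=D_v+h\cdot\nabla$ with $h=v'-v$. Then $Wf$ is a sum of terms
\begin{equation}\label{expand}
(W_1h)\cdots(W_lh)(W_0f),\qquad l\le m,\quad\sum_j|W_j|=|W|,
\end{equation}
in which the words $W_j$ contain $m-l$ copies of $D_v$ altogether. Such a term is
\[
\lesssim A\Lambda^{|W|}(\mu/\Lambda)^{l+\min\{m-l,m_0\}}\le A\Lambda^{|W|}(\mu/\Lambda)^{\min\{m,m_0\}}.
\]

The first two claims of (iv) follow from the same expansion, applied to $\partial_t=D_v-v\cdot\nabla$ and to $D_v=\partial_t+v\cdot\nabla$. For the third, let $X$ be one of the coordinates $r,z,t$. Since $v=O(1)$, we have $|WX|\lesssim\fF(W)/\mu$ for every non-empty word. The chain rule then gives $h=O(1)$. Likewise, in (v) we have $|W\Theta|\lesssim\fF(W)$ for every non-empty word, and the chain rule applies.

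For (vi), let $\partial^\gamma$ be a purely spatial derivative. Then
\begin{equation}\label{commute}
D_v\partial^\gamma f=\partial^\gamma(Bf+g)-[\partial^\gamma,v\cdot\nabla]f.
\end{equation}
The commutator is a sum of products of $\partial^{\gamma'}\nabla v$ and $\partial^{\gamma''}f$ with $|\gamma'|+|\gamma''|=|\gamma|$. Gronwall's inequality along a trajectory and induction on $|\gamma|$ give $|\partial^\gamma f|\lesssim A\Lambda^{|\gamma|}$.

A word with $m\ge1$ copies of $D_v$ has the form $W=W'D_v\partial^\gamma$. Apply $W'$ to \eqref{commute}. The right-hand side then involves only $m-1$ copies of $D_v$, so induction on $m$ gives
\[
|Wf|\lesssim A\tau^{-1}\Lambda^{|W|-1}(\mu/\Lambda)^{\min\{m-1,m_0\}}\le A\,\fF(W).\qedhere
\]
\end{proof}

\subsection*{Mollification}

\begin{proof}[Proof of Lemma~\ref{moll}]
Expand $\partial_t=D_{v_q}-v_q\cdot\nabla$ as in \eqref{expand}. From \eqref{ind1} and \eqref{ind3} we obtain
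\[
|\partial^\gamma v_q|\lesssim\lambda^{\eps+(1+\eps)|\gamma|}\quad(|\gamma|\le L+1),\qquad
|\partial^\gamma E_q|\lesssim\lambda^{(1+\eps)|\gamma|}\quad(|\gamma|\le L).
\]
As $|v_q|\lesssim1$ by \eqref{ind0}, both are $\lesssim\ell^{-|\gamma|}$. The sup bounds also give $|\partial^\gamma v|+|\partial^\gamma E|\lesssim\ell^{-|\gamma|}$ for all $\gamma$. Taylor's formula and the moment conditions yield
\begin{equation}\label{taylor}
\begin{aligned}
|\partial^\gamma(v-v_q)|&\lesssim\lambda^{-\eps L}\ell^{-|\gamma|}&&(|\gamma|\le L+1),\\
|\partial^\gamma(E-E_q)|&\lesssim\lambda^{-\eps L}\ell^{-|\gamma|}&&(|\gamma|\le L).
\end{aligned}
\end{equation}
Since $\eps L\ge M+5$ and $\ell^{-1}\le\lambda_+\le\lambda^2$, the four listed fields are negligible.

Now let $f$ be one of $v$, $\nabla v$, $E$, let $f_q$ be its unmollified counterpart, and let $A$ be the asserted amplitude. We have $A\ge\lambda^{-1}$ and $\fA(W)\ge\lambda^{-M}\Lambda^{|W|}$. Any quantity which is $\lesssim\lambda^{-M-1}\Lambda^{|W|}$ is therefore acceptable. If $|W|>L$, then
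\[
|Wf|\lesssim\ell^{-|W|-1}\le\lambda^{2-\eps L}\Lambda^{|W|},
\]
which is acceptable.

If $|W|\le L$, let $W_q$ be the word obtained by replacing $D_v$ with $D_{v_q}$. Write $Wf-W_qf_q$ in terms of ordinary derivatives. Every term contains one of the differences in \eqref{taylor}, so
\[
|Wf-W_qf_q|\lesssim\lambda^{-\eps L}\ell^{-|W|-1},
\]
which is again acceptable. It remains to estimate $W_qf_q$, and here we use $\fF_q(W_q)\le\lambda^{-2\eps|W|}\fA(W)$. For $\nabla v$ and $E$ the claim follows from \eqref{ind2} and \eqref{ind3}. For $v$ it follows from \eqref{ind1} if $|W|\ge1$, and from \eqref{ind0} if $W$ is empty.
\end{proof}

\end{document}
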